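\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cK{{\mathcal K}}
\def\eps{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\title[Finite energy Bohmian trajectories]{Existence, uniqueness and stability of Bohmian trajectories for finite energy wave functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

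\begin{document}

\begin{abstract}
We prove that every finite energy weak solution of the Schr\"odinger equation guides a unique flow of Bohmian trajectories. The dimension is arbitrary, the wave function may vanish, and the electromagnetic potentials may be singular and time dependent. The classical existence theorems need a continuously differentiable current, and the DiPerna--Lions method needs two derivatives of the wave function.
\newline
The proof uses only two identities satisfied by the Madelung variables. We show that any solution of the continuity equation with finite action, integrable Fisher information and integrable vorticity is transported by a unique flow, and that this flow is stable under weak convergence.
\newline
For Coulomb systems, a local smoothing estimate extends the result to all initial data in $H^{1/2}$. This exponent is optimal, already for the free equation.
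\end{abstract}

\subjclass[2020]{35Q40, 35Q49, 34A12, 81Q65}
\keywords{Bohmian mechanics, quantum hydrodynamics, Madelung transformation, Lagrangian flows, finite energy weak solutions}

\maketitle

\section{Introduction and main results}

\subsection{Problem setup}
Let $\psi:[0,T]\times\R^d\to\C^q$ be a normalized solution of
\begin{equation}\label{eq:S}
i\partial_t\psi=\tfrac12(-i\nabla-A)^2\psi+V\psi,
\end{equation}
where $A(t,x)$ is a real vector field and $V(t,x)$ is a Hermitian matrix. Its position density and current density are
\begin{equation}\label{eq:mad}
\rho=|\psi|^2,\qquad J=\RE\big(\psi^*(-i\nabla-A)\psi\big).
\end{equation}
This paper is concerned with the guiding equation
\begin{equation}\label{eq:ode}
\dot X(t)=v(t,X(t)),\qquad v=J/\rho.
\end{equation}
In Bohmian mechanics \cite{Bohm} one takes $d=3N$, and \eqref{eq:ode} is the law of motion of $N$ particles. The predictions of that theory rest on the existence of a flow which carries $|\psi(0)|^2$ to $|\psi(t)|^2$. In quantum hydrodynamics \cite{Mad}, the same equation defines the paths of the fluid particles.

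The natural class for \eqref{eq:S} is that of finite energy solutions. There the velocity is only known to belong to $L^2(\rho\,dx)$. It is singular at the nodes of $\psi$, and even away from the nodes neither its gradient nor its divergence needs to be a measure. We address the question whether such a wave function still determines the trajectories. To our knowledge this was open even for $A=0$ and $V=0$, when $d\geq2$.

\subsection{Comparison with earlier results}
Almost sure global existence for \eqref{eq:ode} was proved by Berndl, D\"urr, Goldstein, Peruzzi and Zangh\`i \cite{BDGPZ}. They assume that the potential is smooth outside a small singular set, and that $\psi(0)$ lies in the domain of every power of the Hamiltonian $H$. Teufel and Tumulka \cite{TT} gave a simpler proof for currents of class $C^1$, which also covers magnetic fields and spin. For Coulomb systems such domain conditions are restrictive, see \cite{FLLS}. For instance, a Gaussian is not in the domain of $H^2$ for the hydrogen atom.

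Some related objects are available at the energy level. Carlen \cite{Carlen} constructed the diffusions of Nelson's stochastic mechanics under a finite energy condition, so our question asks for a deterministic counterpart of his theorem. Markowich, Paul and Sparber \cite{MPS} attached a phase space measure to every $H^1$ wave function. The superposition principle \cite{AC} provides a probability measure on solutions of \eqref{eq:ode} with the correct marginals. It does not tell whether this measure is unique, or whether the initial position determines the path.

For rough vector fields, uniqueness of the flow is known under Sobolev regularity \cite{DL,CD}, under $BV$ regularity \cite{Amb,BB}, and when the gradient is a singular integral of an $L^1$ function \cite{BC}. It fails for general bounded divergence free fields \cite{Dep}. Since $\nabla v$ contains $\nabla^2\psi$, these theories require two derivatives of the wave function. The energy provides one, and local smoothing \cite{CS} adds only one half. Fractional regularity of the hydrodynamic variables, recently studied in \cite{HSW}, therefore does not bring \eqref{eq:ode} within their range.

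\subsection{The Madelung transform as a div--curl system}
We follow the strategy used by Antonelli, Marcati and Scandone \cite{AMS} for the quantum Euler--Maxwell system. They derive the hydrodynamic identities directly for a weak solution of the wave function dynamics, and they use smoothing estimates to supply the regularity that the conservation laws do not give. The identities are expressed through the variables $\sqrt\rho$ and $\Lambda=J/\sqrt\rho$, which the polar factorization of \cite{AM} defines also in the presence of vacuum.

We need two of these identities, the continuity equation and the generalized irrotationality condition:
\begin{equation}\label{eq:divcurl}
\diver J=-\partial_t\rho,\qquad \nabla\wedge J=2\nabla\sqrt\rho\wedge\Lambda-\rho B.
\end{equation}
Here $(a\wedge b)_{il}=a_ib_l-a_lb_i$, and $B=\nabla\wedge A$ when $\psi$ is scalar. We regard \eqref{eq:divcurl} as a div--curl system for $J$. The curl is integrable. The divergence is not, but it is the time derivative of a function which has one more space derivative than $J$.

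\subsection{Integrating the velocity field}
By \eqref{eq:divcurl}, the part of $v$ at scale $2^{-k}$ has the form $\partial_tc_k+r_k$. The field $r_k$ has an integrable gradient. The gradient of $\partial_tc_k$ is of size $2^k$, but it oscillates in time, so its effect on nearby trajectories can be estimated by an integral of Young type \cite{Young}. Young integration has been used in a related way in regularization by noise \cite{CG}.

Both estimates are critical at the energy level, and they cannot be summed over $k$. However, two trajectories which separate must cross every small dyadic distance, and they do so in disjoint time intervals. Averaging over many such crossings compensates for the divergence of the sums. This last step adapts the use of equi-integrability in the logarithmic estimates of \cite{Jabin,BC}.

\subsection{Main results}
Let $\Gamma=C([0,T];\R^d)$ with the uniform norm, and write $\rho_t$ for the measure $\rho(t,x)\,dx$. We fix a Borel representative of $v$, with $v=0$ on $\{\rho=0\}$.

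A \emph{regular ensemble} is a finite positive measure $\PP$ on $\Gamma$ which is concentrated on absolutely continuous solutions of \eqref{eq:ode}, and whose marginal at each time $t$ is at most $C_\PP\,\rho_t$, for some constant $C_\PP$. By Fubini's theorem, this notion does not depend on the representative of $v$.

\begin{definition}\label{def:flow}
The pair $(\rho,J)$ has a unique flow if there is a Borel map $x\mapsto X(\cdot,x)\in\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] (existence) For $\rho_0$-a.e.\ $x$, the curve $X(\cdot,x)$ is an absolutely continuous solution of \eqref{eq:ode} with $X(0,x)=x$.
\item[(ii)] (equivariance) $X(t,\cdot)_\#\rho_0=\rho_t$ for every $t\in[0,T]$.
\item[(iii)] (uniqueness) Every regular ensemble equals $X_\#\mu$, where $\mu$ is its marginal at time $0$.
\item[(iv)] (invertibility) For every $t$, the map $X(t,\cdot)$ is injective outside a $\rho_0$-null set.
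\end{itemize}
\end{definition}

In particular, any map satisfying (i) and (ii) agrees with $X$ outside a $\rho_0$-null set. On the potentials we impose only a local form bound.

\begin{hyp}\label{ass}
For every $R>0$ there is $C_R$ such that, for a.e.\ $t$ and all $f\in C_c^\infty(B_R)$,
\[
\int\big(|V|+|A|^2+|\nabla\wedge A|\big)(t,x)\,|f(x)|^2\,dx\leq C_R\|f\|_{H^1}^2 .
\]
\end{hyp}

\begin{theorem}\label{th:main}
Let $d,q\geq1$ and let Assumption \ref{ass} hold. Let $\psi$ be a weak solution of \eqref{eq:S} in the sense of Definition \ref{def:weak}, for instance one of finite energy, with $\|\psi(0)\|_{L^2}=1$. Then the pair \eqref{eq:mad} has a unique flow.
\end{theorem}

The potentials may depend on $\psi$. Thus the theorem applies to the finite energy weak solutions of the nonlinear Maxwell--Schr\"odinger system considered in \cite{AMS}.

For Coulomb systems we can go below the energy space. Let
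\begin{equation}\label{eq:coulomb}
H=-\tfrac12\Delta+V,\qquad V(x)=\sum_{\nu}\frac{Z_\nu}{|\Pi_\nu x-y_\nu|}.
\end{equation}
The sum is finite and possibly empty, $Z_\nu\in\R$, $y_\nu\in\R^3$, and the maps $\Pi_\nu:\R^d\to\R^3$ are linear and onto. This includes all atoms and molecules, with arbitrary masses and charges.

\begin{theorem}\label{th:coulomb}
Let $H$ be given by \eqref{eq:coulomb}, let $T>0$, and set $\psi(t)=e^{-itH}\psi_0$.
\begin{itemize}
\item[(i)] For every normalized $\psi_0\in H^{1/2}$, the pair \eqref{eq:mad} has a unique flow $X$.
\item[(ii)] If the normalized data $\psi_0^{(j)}$ are bounded in $H^{1/2}$ and converge to $\psi_0$ in $L^2$, then their flows satisfy
\begin{equation}\label{eq:conv}
\sup_{0\leq t\leq T}|X^{(j)}(t,\cdot)-X(t,\cdot)|\to0\quad\text{in $\rho_0$-measure}.
\end{equation}
\item[(iii)] Let $V=0$ and $0\leq s<\frac12$. There is $\psi_0\in H^s$ such that no vector field $J\in L^1_{\rm loc}((0,T)\times\R^d)$ satisfies $\partial_t|\psi|^2+\diver J=0$.
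\end{itemize}
\end{theorem}

By uniqueness, the flows for different $T$ are consistent and define a global flow. By (ii), it is the limit of the classical flows of \cite{BDGPZ,TT}.

Both theorems rest on a statement about the continuity equation alone.

\begin{definition}\label{def:adm}
A pair $(\rho,J)$ is admissible if the following conditions hold.
\begin{itemize}
\item[(i)] (continuity equation) $(\rho_t)_{t\in[0,T]}$ is a narrowly continuous curve of probability measures, with a density $\rho(t,\cdot)$ for a.e.\ $t$. Moreover $\langle x\rangle^{-1}J\in L^1((0,T)\times\R^d)$ and $\partial_t\rho+\diver J=0$ in distributions.
\item[(ii)] (hydrodynamic state) $\sqrt\rho\in L^2(0,T;H^1_{\rm loc})$ and $J=\sqrt\rho\,\Lambda$, where $\Lambda\in L^2(0,T;L^2_{\rm loc})$ vanishes on $\{\rho=0\}$.
\item[(iii)] (integrable vorticity) $\nabla\wedge J$ belongs to $L^1(0,T;L^1_{\rm loc})$ and vanishes a.e.\ on $\{\rho=0\}$.
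\end{itemize}
For such a pair we set
\[
\mathcal I_R(\rho,J)=\int_0^T\!\!\int_{B_R}|\nabla\sqrt\rho|^2+|\Lambda|^2+|\nabla\wedge J|\,dxdt+\|\langle x\rangle^{-1}J\|_{L^1}.
\]
\end{definition}

Given (ii), condition (iii) says that the second identity in \eqref{eq:divcurl} holds for some $B$ with $\rho B\in L^1(0,T;L^1_{\rm loc})$.

\begin{theorem}\label{th:flow}
Every admissible pair has a unique flow.
\end{theorem}

\begin{theorem}\label{th:stab}
Let $(\rho^{(j)},J^{(j)})$ and $(\rho,J)$ be admissible, and assume that $\sup_j\mathcal I_R(\rho^{(j)},J^{(j)})<\infty$ for every $R$. If $\rho^{(j)}_0\to\rho_0$ in total variation and $J^{(j)}\to J$ in distributions, then the flows satisfy \eqref{eq:conv}.
\end{theorem}

\begin{corollary}\label{cor}
The following pairs have a unique flow.
\begin{itemize}
\item[(i)] The density and the current of any finite energy weak solution, of unit mass, of the quantum Euler--Maxwell system in the sense of \cite{AMS}. The solution need not come from a wave function.
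\item[(ii)] The pair $(\rho,\rho v)$, where $\rho_t$ is a curve of finite action in the quadratic Wasserstein space with $\sqrt\rho\in L^2(0,T;H^1)$, and $v$ is its tangent velocity field.
\end{itemize}
\end{corollary}

\begin{remark}
As in the DiPerna--Lions theory, uniqueness refers to flows and ensembles. We make no claim about individual integral curves of a chosen representative of $v$; their uniqueness can fail even for Sobolev fields \cite{BCD}. Similarly, we only know that almost every trajectory avoids the nodes at almost every time. For spinors we use the current \eqref{eq:mad}, without the additional curl of the spin density.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:prel} contains an endpoint Young inequality, the hydrodynamic identities for weak solutions, and a family of averaging operators adapted to the density. In Section \ref{sec:apr} we decompose the velocity field. In Section \ref{sec:sep} we prove that distinct trajectories do not meet. Section \ref{sec:ls} deals with local smoothing for Coulomb systems and with its optimality. The main results are proved in Section \ref{sec:fin}.

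\section{Preliminaries}\label{sec:prel}
We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $\nabla_A=-i\nabla-A$ and $(f,g)=\int f^*g\,dx$. The symbol $\iint$ denotes integration over $(0,T)\times\R^d$. The ball $B_R$ is open, and $\Gamma_R\subset\Gamma$ is the open set of curves with values in $B_R$. Unless a dependence is indicated, the constants in $\lesssim$ depend only on $d$ in Sections \ref{sec:prel}--\ref{sec:sep}.

We shall use three known results.

The first is the superposition principle \cite[Theorem 3.4]{AC}. Let $\mu_t$ be a narrowly continuous curve of probability measures such that $\partial_t\mu+\diver(b\mu)=0$ and $\int_0^T\!\int\langle x\rangle^{-1}|b|\,d\mu_tdt<\infty$. Then there is a probability measure on $\Gamma$ with marginals $\mu_t$, concentrated on absolutely continuous integral curves of $b$.

The second is the Poincar\'e inequality for log-concave probability measures \cite{Bob}. We need it for $\eta(x)=c_de^{-\langle x\rangle}$, normalized by $\int\eta=1$:
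\begin{equation}\label{eq:poinc}
\int\Big|f-\int f\eta\Big|^2\eta\,dx\lesssim\int|\nabla f|^2\eta\,dx .
\end{equation}

The third is the Kato--Yajima estimate \cite{KY}:
\begin{equation}\label{eq:KY}
\big\||y|^{-1}e^{it\Delta/2}f\big\|_{L^2(\R\times\R^3)}\lesssim\|f\|_{L^2(\R^3)}.
\end{equation}

For a continuous function $h$ on a compact interval $I$, let
\[
[h]_I=\sup\Big(\sum_l|h(t_l)-h(t_{l-1})|^2\Big)^{1/2},
\]
where the supremum is taken over all partitions of $I$. This is a seminorm, and $[h]_I\leq\|\dot h\|_{L^1(I)}$ when $h$ is absolutely continuous. The next lemma is a concrete form of the duality between the spaces $U^2$ and $V^2$, see \cite{HHK}.

\begin{lemma}\label{le:young}
Let $a,h$ be absolutely continuous on $I=[t_-,t_+]$, with values in matrices of compatible sizes. Assume that, for some $\lambda>0$ and $f,g\geq0$,
\[
|a|\leq\lambda^{-1}f+\lambda^{-2}g,\qquad|\dot a|\leq\lambda f+g\qquad\text{a.e. on }I.
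\]
Then, with a constant independent of $\lambda$ and $I$,
\[
\Big[\int_{t_-}^{\,\cdot}\dot a\,h\,dt\Big]_I\lesssim\big(\|f\|_{L^2(I)}+\|g\|_{L^1(I)}\big)\big(\|h\|_{L^\infty(I)}+[h]_I\big).
\]
\end{lemma}

\begin{proof}
For an interval $I'\subset I$ put $\eps(I')=\|f\|_{L^2(I')}+\|g\|_{L^1(I')}$. If the intervals $I_l$ form a partition of $I'$, then $\sum_l\eps(I_l)^2\leq\eps(I')^2$ by Minkowski's inequality. It is therefore enough to prove that, for every $I'$,
\begin{equation}\label{eq:young1}
\Big|\int_{I'}\dot a\,h\,dt\Big|\lesssim\eps(I')\big(\|h\|_{L^\infty(I)}+[h]_I\big).
\end{equation}
If $|I'|\leq2\lambda^{-2}$, then $\int_{I'}|\dot a|\leq2\eps(I')$, and \eqref{eq:young1} follows.

Otherwise, divide $I'$ into intervals $I_l=[t_{l-1},t_l]$, $1\leq l\leq K$, with lengths between $\lambda^{-2}$ and $2\lambda^{-2}$. We have $\int_{I_l}|\dot a|\leq2\eps(I_l)$, and the mean of $|a|$ over $I_l$ is at most $\eps(I_l)$. Hence $\sup_{I_l}|a|\leq3\eps(I_l)$. Summation by parts gives
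\begin{align*}
\int_{I'}\dot a\,h\,dt={}&a(t_K)h(t_K)-a(t_0)h(t_0)-\sum_la(t_l)\big(h(t_l)-h(t_{l-1})\big)\\
&+\sum_l\int_{I_l}\dot a\,\big(h-h(t_{l-1})\big)\,dt .
\end{align*}
The right hand side is bounded by $6\eps(I')\|h\|_{L^\infty}+5\sum_l\eps(I_l)\osc_{I_l}h$. Since $\sum_l(\osc_{I_l}h)^2\leq[h]_I^2$, the Cauchy--Schwarz inequality yields \eqref{eq:young1}.
\end{proof}

\subsection{Weak solutions and their hydrodynamic variables}
Under Assumption \ref{ass}, the form $\frac12(\nabla_Af,\nabla_Ag)+(f,Vg)$ defines the right hand side of \eqref{eq:S} as a map from $H^1_{\rm loc}$ to $H^{-1}_{\rm loc}$, with bounds that are uniform in time.

\begin{definition}\label{def:weak}
A weak solution of \eqref{eq:S} is a function
\[
\psi\in C([0,T];L^2)\cap L^2(0,T;H^1_{\rm loc}),\qquad\langle x\rangle^{-1}\nabla_A\psi\in L^2((0,T)\times\R^d),
\]
which satisfies the equation in $L^2(0,T;H^{-1}_{\rm loc})$. It has finite energy if in addition $\nabla_A\psi\in L^\infty(0,T;L^2)$.
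\end{definition}

The following lemma is a local, vector valued version of the identities used in \cite{AM,AMS}.

\begin{lemma}\label{le:polar}
Under the hypotheses of Theorem \ref{th:main}, the pair \eqref{eq:mad} is admissible. Moreover,
\begin{equation}\label{eq:IR}
\mathcal I_R(\rho,J)\lesssim_{R,A,T}\|\psi\|_{L^2(0,T;H^1(B_{2R}))}^2+\|\langle x\rangle^{-1}\nabla_A\psi\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
For every real $\zeta\in C_c^\infty(\R^d)$ we have $\zeta\psi\in L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$. We may thus test the equation with $\zeta\psi$ and take the imaginary part. This gives $\frac d{dt}\int\zeta\rho=\int\nabla\zeta\cdot J$. Since $|J|\leq|\psi||\nabla_A\psi|$, we have $\langle x\rangle^{-1}J\in L^1$. Letting $\zeta$ tend to $1$ through dilations of a fixed cut-off, we see that the mass is conserved.

Let $\varphi$ be the polar factor equal to $\psi/|\psi|$ where $\psi\neq0$ and to $0$ elsewhere. Then $\nabla\sqrt\rho=\RE(\varphi^*\nabla\psi)$, and $J=\sqrt\rho\,\Lambda$ with $\Lambda=\RE(\varphi^*\nabla_A\psi)$. Finally, for a.e.\ $t$,
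\[
(\nabla\wedge J)_{il}=2\IM(\partial_i\psi^*\partial_l\psi)-(\nabla\rho\wedge A)_{il}-\rho\,(\nabla\wedge A)_{il}.
\]
This identity holds for smooth $\psi$. It extends by density, because Assumption \ref{ass} makes $J$ and each term on the right continuous from $H^1_{\rm loc}$ to $L^1_{\rm loc}$. The right hand side vanishes a.e.\ on $\{\psi=0\}$, since $\nabla\psi$ does. The same formulas give \eqref{eq:IR}.
\end{proof}

\subsection{Localization and weighted averages}\label{sse:loc}
Let $(\rho,J)$ be admissible. The family $(\rho_t)$ is tight, so for all large $R\geq1$ we have $\rho_t(B_R)\geq\frac12$ for every $t$. Fix such an $R$, and fix $\chi\in C_c^\infty(B_{2R};[0,1])$ with $\chi=1$ on $B_R$ and $|\nabla\chi|\leq2$. We set
\[
u=\chi\sqrt\rho,\qquad\ell=\chi\Lambda,\qquad\varrho=u^2,\qquad m=u\ell=\varrho v,\qquad\sigma=2\nabla\chi\cdot\Lambda .
\]
These functions satisfy
\begin{equation}\label{eq:loc}
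\partial_t\varrho+\diver m=u\sigma,\qquad\nabla\wedge m=\Omega:=\chi^2\nabla\wedge J+2\chi\nabla\chi\wedge J.
\end{equation}
All our estimates will be expressed through
\[
E=u^2+|\nabla u|^2+|\ell|^2+\sigma^2+|\Omega|,\qquad\iint E\lesssim T+\mathcal I_{2R}(\rho,J).
\]
Every term of $E$ vanishes a.e.\ on $\{\varrho=0\}$. Here we use Definition \ref{def:adm} and the fact that $\nabla\chi=0$ where $\chi=0$. By dominated convergence,
\begin{equation}\label{eq:equi}
\lim_{L\to\infty}\iint(E-L\varrho)_+=0 .
\end{equation}

For a kernel $\kappa$ and an integer $k\geq0$, let $\kappa_k(x)=2^{kd}\kappa(2^kx)$. With $\eta$ as in \eqref{eq:poinc}, and with convolutions taken in space only, we define
\[
\varrho_k=\eta_k*\varrho,\qquad m_k=\eta_k*m,\qquad\cA_kp=\frac{\eta_k*p}{\varrho_k},\qquad v_k=\cA_km .
\]
The function $\varrho_k$ is continuous and strictly positive on $[0,T]\times\R^d$.

\begin{lemma}\label{le:av}
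Let $p\in L^1((0,T)\times\R^d)$ be non-negative. Then:
\begin{itemize}
\item[(i)] $\cA_kp(t,y)\lesssim\cA_kp(t,x)$ whenever $|x-y|\leq2^{-k}$;
\item[(ii)] $\iint\varrho\,\cA_kp\lesssim\iint p$.
\end{itemize}
Moreover, $v_k\to v$ in $L^1(\varrho\,dxdt)$.
\end{lemma}

\begin{proof}
Part (i) follows from $|\nabla\log\eta_k|\leq2^k$.

For (ii), tile $\R^d$ by cubes $Q$ of side $2^{-k}$. On $Q$ we have $\varrho_k\gtrsim|Q|^{-1}\int_Q\varrho$, so that $\int_Q\varrho/\varrho_k\lesssim|Q|$. Hence, for every $y$,
\[
\int\eta_k(x-y)\frac{\varrho(x)}{\varrho_k(x)}\,dx\lesssim\sum_Q|Q|\sup_{x\in Q}\eta_k(x-y)\lesssim1,
\]
and Fubini's theorem gives (ii).

By (ii), the maps $b\mapsto\cA_k(\varrho b)$ are uniformly bounded on $L^1(\varrho\,dxdt)$. For bounded $b$ we have $\cA_k(\varrho b)\to b$ in this space, by Lebesgue's differentiation theorem and dominated convergence. By density the same holds for $b=v$.
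\end{proof}

\section{A priori estimates for the velocity field}\label{sec:apr}
In this section we solve the div--curl system \eqref{eq:loc} one scale at a time. We keep the notation of Section \ref{sse:loc}, and we put
\[
g_k=\cA_kE\geq1,\qquad G_k=g_k+g_{k+1}.
\]

\begin{proposition}\label{pr:dec}
For every $k\geq0$ there is a decomposition
\begin{equation}\label{eq:dec}
v_{k+1}-v_k=\partial_tc_k+r_k,\qquad c_k\in W^{1,1}\big(0,T;C^2(\overline{B_R})\big),
\end{equation}
such that, for a.e.\ $t$ and all $x$,
\begin{gather}
2^k|r_k|+|\nabla r_k|\lesssim G_k,\qquad|\nabla v_0|\lesssim G_0,\label{eq:r}\\
4^k|c_k|+2^k|\nabla c_k|+|\nabla^2c_k|\lesssim G_k^{1/2},\qquad|\partial_tc_k|\lesssim G_k^{1/2}+2^{-k}G_k,\label{eq:c}\\
2^k|\nabla c_k|+2^{-k}|\partial_t\nabla c_k|\lesssim f_k+2^{-k}G_k.\label{eq:cfine}
\end{gather}
Here $f_k=(\cA_kp_k)^{1/2}$ for suitable integrable functions $p_k\geq0$, and
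\begin{equation}\label{eq:F}
F:=\sum_{k\geq0}f_k^2\quad\text{satisfies}\quad\iint\varrho F\lesssim\iint E .
\end{equation}
\end{proposition}

Let $\cK$ be the class of smooth kernels $\kappa$ such that $|\partial^\alpha\kappa|\leq C_\alpha\eta$ for every multi-index $\alpha$. It contains $\eta$ and $\eta_1$, and it is stable under differentiation. The summability in \eqref{eq:F} comes from the following lemma.

\begin{lemma}\label{le:LP}
Let $\kappa\in\cK$ satisfy $\int\kappa=0$, and let $|b|^2\leq E$. Define
\[
p_k=\sum_{|\alpha|\leq d}|(\partial^\alpha\kappa)_k*b|^2 .
\]
Then $\sum_k\iint p_k\lesssim_\kappa\iint E$, and
\[
|\kappa_k*(ub)|\lesssim_\kappa\varrho_k\big((\cA_kp_k)^{1/2}+2^{-k}g_k\big).
\]
\end{lemma}

\begin{proof}
Each $\partial^\alpha\kappa$ is a Schwartz function with zero integral. Therefore the sum $\sum_k|\widehat{\partial^\alpha\kappa}(2^{-k}\xi)|^2$ is bounded in $\xi$, and the first claim follows from Plancherel's theorem.

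Fix $(t,x)$ and let $\bar u=(\eta_k*u)(x)$, so that $0\leq\bar u\leq\varrho_k(x)^{1/2}$. We write
\[
\kappa_k*(ub)(x)=\bar u\,(\kappa_k*b)(x)+\int\kappa_k(x-y)\big(u(y)-\bar u\big)b(y)\,dy .
\]
The Sobolev inequality on the ball of center $x$ and radius $2^{-k}$ gives $|\kappa_k*b|^2\lesssim\eta_k*p_k$ at $x$. This controls the first term. By the Cauchy--Schwarz inequality and the rescaled form of \eqref{eq:poinc}, the second term is bounded by a constant times
\[
2^{-k}(\eta_k*|\nabla u|^2)^{1/2}(\eta_k*|b|^2)^{1/2}\leq2^{-k}\varrho_kg_k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:dec}]
\textbf{The decomposition.} Let $\phi$ be the smooth radial solution of $\Delta\phi=\eta_1-\eta$ which vanishes at infinity. Since $\eta_1-\eta$ has zero integral,
\[
\phi'(r)=-r^{1-d}\int_r^\infty\tau^{d-1}(\eta_1-\eta)(\tau)\,d\tau .
\]
Thus $\phi$ and all its derivatives are $O(e^{-r})$, that is, $\phi\in\cK$. By scaling, $\eta_{k+1}-\eta_k=4^{-k}\Delta\phi_k$.

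By \eqref{eq:loc} we have $\Delta m=\nabla(u\sigma-\partial_t\varrho)+\diver\Omega$, where $(\diver\Omega)_l=\sum_i\partial_i\Omega_{il}$. Hence $m_{k+1}-m_k=\partial_tW_k+S_k$, with
\[
W_k=-4^{-k}\phi_k*\nabla\varrho,\qquad S_k=4^{-k}\phi_k*\big(\nabla(u\sigma)+\diver\Omega\big).
\]
We also have the algebraic identity
\[
\varrho_k(v_{k+1}-v_k)=m_{k+1}-m_k-(\varrho_{k+1}-\varrho_k)v_{k+1}.
\]
So the decomposition in \eqref{eq:dec} holds with
\begin{equation}\label{eq:cr}
c_k=\frac{W_k}{\varrho_k},\qquad r_k=\frac{S_k}{\varrho_k}-W_k\,\partial_t\varrho_k^{-1}-\frac{\varrho_{k+1}-\varrho_k}{\varrho_k}\,v_{k+1}.
\end{equation}
By \eqref{eq:loc}, the functions $\varrho_k$ and $W_k$ belong to $W^{1,1}(0,T;C^2(\overline{B_R}))$. So does $c_k$, because $\varrho_k$ is bounded below on $[0,T]\times\overline{B_R}$.

\textbf{Proof of \eqref{eq:r} and \eqref{eq:c}.} We write $P=O_k(w)$ if $|\partial_x^\alpha P|\leq C_\alpha2^{k|\alpha|}w$ pointwise for every $\alpha$, with $C_\alpha$ independent of $k$. This notation respects products. If $\kappa\in\cK$, then $\kappa_k*p=O_k(\eta_k*|p|)$. In particular,
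\[
\varrho_k=O_k(\varrho_k),\qquad\varrho_k^{-1}=O_k(\varrho_k^{-1}),\qquad S_k=O_k(2^{-k}\varrho_kg_k).
\]
If $|b|^2\leq E$, the Cauchy--Schwarz inequality gives $\kappa_k*(ub)=O_k(\varrho_kg_k^{1/2})$. Now we use
\[
\nabla\varrho=2u\nabla u,\qquad\partial_t\varrho=u\sigma-\diver(u\ell),\qquad\varrho_{k+1}-\varrho_k=2^{-k}\sum_i(\partial_i\phi)_k*\partial_i\varrho .
\]
They show that each of the functions
\begin{equation}\label{eq:list}
m_k,\quad\nabla\varrho_k,\quad2^{-k}\partial_t\varrho_k,\quad2^k(\varrho_{k+1}-\varrho_k),\quad4^kW_k,\quad\partial_tW_k
\end{equation}
is $O_k(\varrho_kg_k^{1/2})$. Consequently,
\begin{equation}\label{eq:inv}
v_k=O_k(g_k^{1/2}),\qquad\nabla\varrho_k^{-1},\ 2^{-k}\partial_t\varrho_k^{-1}=O_k(\varrho_k^{-1}g_k^{1/2}).
\end{equation}
Inserting these bounds in \eqref{eq:cr}, we find
\[
r_k=O_k(2^{-k}G_k),\qquad c_k=O_k(4^{-k}g_k^{1/2}),\qquad\partial_tc_k=O_k(g_k^{1/2}+2^{-k}g_k).
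\]
Together with $|\nabla v_0|\lesssim g_0^{1/2}\leq G_0$, this proves \eqref{eq:r} and \eqref{eq:c}.

\textbf{Proof of \eqref{eq:cfine} and \eqref{eq:F}.} We differentiate $c_k=W_k\varrho_k^{-1}$. The terms in which a derivative falls on $\varrho_k^{-1}$ are estimated by \eqref{eq:list} and \eqref{eq:inv}, and we obtain
\[
|\nabla c_k-\varrho_k^{-1}\nabla W_k|\lesssim4^{-k}g_k,\qquad|\partial_t\nabla c_k-\varrho_k^{-1}\partial_t\nabla W_k|\lesssim g_k .
\]
The remaining terms have components
\begin{align*}
2^k\partial_i(W_k)_l&=-2(\partial_i\phi)_k*(u\,\partial_lu),\\
2^{-k}\partial_t\partial_i(W_k)_l&=\sum_{i'}(\partial_i\partial_l\partial_{i'}\phi)_k*(u\,\ell_{i'})-2^{-k}(\partial_i\partial_l\phi)_k*(u\sigma).
\end{align*}
All the kernels here belong to $\cK$ and have zero integral. We apply Lemma \ref{le:LP} to each of these finitely many convolutions, and we let $p_k$ be the sum of the resulting functions. This gives \eqref{eq:cfine}. Finally, \eqref{eq:F} follows from Lemma \ref{le:av}(ii).
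\end{proof}

\section{Separation of trajectories}\label{sec:sep}
The following proposition is the core of the uniqueness proof.

\begin{proposition}\label{pr:sep}
Let $(\rho,J)$ be admissible, and let $\pi$ be a measure on $\Gamma\times\Gamma$ whose two marginals are regular ensembles. Then for $\pi$-a.e.\ $(\gamma,\tilde\gamma)$, either $\gamma=\tilde\gamma$, or $\gamma(t)\neq\tilde\gamma(t)$ for all $t\in[0,T]$.
\end{proposition}

We fix $R$ as in Section \ref{sse:loc}. For a function $P(t,x)$, we abbreviate $P(t,\gamma(t))$ to $P(\gamma)$. Since $\varrho=\rho$ on $B_R$, every regular ensemble satisfies
\begin{equation}\label{eq:push}
\int_{\Gamma_R}\int_0^TP(\gamma)\,dt\,d\PP\leq C_\PP\iint\varrho P\qquad\text{for Borel }P\geq0 .
\end{equation}
We call $\gamma\in\Gamma_R$ \emph{good} if it is an absolutely continuous solution of \eqref{eq:ode} and
\[
\liminf_{k\to\infty}\int_0^T|v-v_k|(\gamma)\,dt=0 .
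\]
By \eqref{eq:push}, Lemma \ref{le:av} and Fatou's lemma, $\PP$-a.e.\ curve of $\Gamma_R$ is good.

We first estimate the displacement caused by the small scales,
\[
D_n\gamma(t)=\gamma(t)-\gamma(0)-\int_0^tv_n(\gamma)\,d\tau .
\]

\begin{lemma}\label{le:high}
Let $\gamma$ be good and let $I\subset[0,T]$ be a compact interval. Then
\begin{equation}\label{eq:high}
[D_n\gamma]_I\lesssim\sum_{k\geq n}2^{-k}\big(\beta_k^{1/2}+\beta_k\big),\qquad\beta_k=\int_I(G_k+|v|^2)(\gamma)\,dt .
\end{equation}
Consequently, if a regular ensemble $\PP$ has marginals $\rho_t$, then
\begin{equation}\label{eq:mean}
\int_{\Gamma_R}\|D_n\gamma\|_{L^\infty}\,d\PP\lesssim2^{-n}\Big(1+\iint E\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=2^kc_k(\gamma)$. By \eqref{eq:dec} and the chain rule,
\[
(v_{k+1}-v_k)(\gamma)=2^{-k}\dot a-(\dot\gamma\cdot\nabla)c_k(\gamma)+r_k(\gamma).
\]
By \eqref{eq:r} and \eqref{eq:c}, the last two terms have $L^1(I)$ norm $\lesssim2^{-k}\beta_k$. Moreover \eqref{eq:c} gives
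\[
|a|\lesssim2^{-k}G_k(\gamma)^{1/2},\qquad|\dot a|\lesssim2^kG_k(\gamma)^{1/2}+(G_k+|v|^2)(\gamma).
\]
Lemma \ref{le:young}, with $\lambda=2^k$ and $h=1$, yields $[a]_I\lesssim\beta_k^{1/2}+\beta_k$. We have shown that
\[
[D_k\gamma-D_{k+1}\gamma]_I\lesssim2^{-k}(\beta_k^{1/2}+\beta_k).
\]
Since $\gamma$ is good, $\liminf_k[D_k\gamma]_I=0$, and \eqref{eq:high} follows by summation.

To obtain \eqref{eq:mean}, take $I=[0,T]$ and integrate. By \eqref{eq:push}, Lemma \ref{le:av}(ii) and $\varrho|v|^2\leq E$, we have $\int_{\Gamma_R}\beta_k\,d\PP\lesssim\iint E$ for every $k$.
\end{proof}

Next we bound from below the cost of doubling the distance between two trajectories.

\begin{lemma}\label{le:cross}
Let $\gamma,\tilde\gamma$ be good, and set
\[
h=\tilde\gamma-\gamma,\qquad b_k=(G_k+|v|^2)(\gamma)+(G_k+|v|^2)(\tilde\gamma).
\]
Let $n\geq1$, and let $I$ be a compact interval such that $|h|\leq2^{-n}$ on $I$ and $[h]_I\geq2^{-n-1}$. Then
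\begin{equation}\label{eq:cross}
\mathcal Q:=\int_I\Big(nF(\gamma)+\sum_{k\geq0}\min(1,2^{n-k})\,b_k\Big)dt\gtrsim1 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\mathcal Q<\infty$. Let $z_\theta=\gamma+\theta h\in\Gamma_R$ for $0\leq\theta\leq1$. Then
\begin{equation}\label{eq:hdot}
\dot h=\Big(\int_0^1\nabla v_n(z_\theta)\,d\theta\Big)h+\frac d{dt}\big(D_n\tilde\gamma-D_n\gamma\big),
\end{equation}
where $\nabla v_n$ denotes the Jacobian matrix.

Let $k<n$. On $I$ we have $|z_\theta-\gamma|\leq2^{-k-1}$. By Lemma \ref{le:av}(i), it follows that $G_k(z_\theta)\lesssim G_k(\gamma)$ and $f_k(z_\theta)\lesssim f_k(\gamma)$. Define $a_k=\int_0^1\nabla c_k(z_\theta)\,d\theta$. The chain rule and the bound on $\nabla^2c_k$ in \eqref{eq:c} give
\begin{equation}\label{eq:adot}
\Big|\dot a_k-\int_0^1(\partial_t\nabla c_k)(z_\theta)\,d\theta\Big|\lesssim\big(|v(\gamma)|+|v(\tilde\gamma)|\big)G_k(\gamma)^{1/2}\lesssim b_k .
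\end{equation}
From \eqref{eq:cfine} and \eqref{eq:adot} we obtain
\begin{equation}\label{eq:ak}
|a_k|\lesssim2^{-k}f_k(\gamma)+4^{-k}b_k,\qquad|\dot a_k|\lesssim2^kf_k(\gamma)+b_k .
\end{equation}
Since $v_n=v_0+\sum_{k<n}(\partial_tc_k+r_k)$, estimates \eqref{eq:r} and \eqref{eq:adot} also give
\[
\Big|\int_0^1\nabla v_n(z_\theta)\,d\theta-\sum_{k<n}\dot a_k\Big|\lesssim\sum_{k<n}b_k .
\]

We now integrate \eqref{eq:hdot} and take the seminorm $[\,\cdot\,]_I$. By \eqref{eq:ak}, Lemma \ref{le:young} applies to each term $\dot a_kh$ with $\lambda=2^k$. The last term of \eqref{eq:hdot} is estimated by \eqref{eq:high}. With all norms taken on $I$, the result is
\begin{align*}
[h]_I\lesssim{}&\big(2^{-n}+[h]_I\big)\sum_{k<n}\big(\|f_k(\gamma)\|_{L^2}+\|b_k\|_{L^1}\big)\\
&+2^{-n}\sum_{k\geq n}2^{n-k}\big(\|b_k\|_{L^1}^{1/2}+\|b_k\|_{L^1}\big).
\end{align*}
By the Cauchy--Schwarz inequality,
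\[
\sum_{k<n}\|f_k(\gamma)\|_{L^2}\leq\mathcal Q^{1/2},\qquad\sum_{k\geq n}2^{n-k}\|b_k\|_{L^1}^{1/2}\leq(2\mathcal Q)^{1/2}.
\]
Since $2^{-n}\leq2[h]_I$, we conclude that $[h]_I\lesssim(\mathcal Q^{1/2}+\mathcal Q)[h]_I$. The quantity $[h]_I$ is positive, and it is finite because $h$ is absolutely continuous. This proves \eqref{eq:cross}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sep}]
For an integer $M\geq1$, let $\Sigma_M$ be the set of pairs of good curves such that $h=\tilde\gamma-\gamma$ vanishes at some time and $\|h\|_{L^\infty}\geq2^{-M}$. For any pair of curves, let
\[
\Theta_M=\{t\in[0,T]:\ 0<|h(t)|<2^{-M}\}.
\]
The sets $\Theta_M$ decrease to the empty set, so $\int|\Theta_M|\,d\pi\to0$ as $M\to\infty$.

Take a pair in $\Sigma_M$. For each $n$ with $M\leq n<2M$, there is a compact interval $I_n$ such that $|h|$ takes the values $2^{-n-1}$ and $2^{-n}$ at its endpoints and lies strictly between them inside. The interiors of these intervals are pairwise disjoint and contained in $\Theta_M$. We apply Lemma \ref{le:cross} on each $I_n$, sum over $n$ and divide by $M$. This gives
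\begin{equation}\label{eq:avg}
1\lesssim\int_{\Theta_M}\Big(F(\gamma)+\sum_{k\geq0}w_kb_k\Big)dt,\qquad w_k=\frac{\min(1,2^{2M-k})}M,\qquad\sum_{k\geq0}w_k\leq4 .
\end{equation}

For every $L>0$ we have
\[
F\leq L+(F-L)_+,\qquad|v|^2\leq L+(|v|^2-L)_+,\qquad g_k\leq L+\cA_k\big((E-L\varrho)_+\big),
\]
and $\varrho(|v|^2-L)_+\leq(E-L\varrho)_+$. We insert these bounds in \eqref{eq:avg} and integrate over $\Sigma_M$. Using \eqref{eq:push} for both marginals of $\pi$, and then Lemma \ref{le:av}(ii), we find
\[
\pi(\Sigma_M)\lesssim L\int|\Theta_M|\,d\pi+C_\pi\iint\Big(\varrho(F-L)_++(E-L\varrho)_+\Big),
\]
with $C_\pi$ independent of $L$ and $M$. Let first $M\to\infty$ and then $L\to\infty$. By \eqref{eq:F} and \eqref{eq:equi}, we obtain $\pi(\Sigma_M)\to0$.

The sets $\Sigma_M$ increase with $M$, so they are all $\pi$-null. This proves the claim for pairs in $\Gamma_R\times\Gamma_R$, and $R$ can be taken arbitrarily large.
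\end{proof}

\section{Local smoothing estimates}\label{sec:ls}
Admissibility requires one derivative of $\psi$ only locally in space and on average in time. We show here that, for Coulomb systems, this follows from half a derivative on the initial data. The proof is the usual positive commutator argument.

\begin{proposition}\label{pr:ls}
Let $H$ be given by \eqref{eq:coulomb} and let $\psi_0\in H^{1/2}$. Then $\psi(t)=e^{-itH}\psi_0$ is a weak solution in the sense of Definition \ref{def:weak}, and
\begin{equation}\label{eq:ls}
\|\langle x\rangle^{-1}\nabla\psi\|_{L^2((0,T)\times\R^d)}\lesssim_{H,T}\|\psi_0\|_{H^{1/2}}.
\end{equation}
\end{proposition}

\begin{proof}
Let $U=\sum_\nu|\Pi_\nu x-y_\nu|^{-1}$, so that $|V|\lesssim_HU$ and $|\nabla V|\lesssim_HU^2$. Hardy's inequality gives $\|Uf\|_{L^2}\lesssim_H\|\nabla f\|_{L^2}$. Hence Assumption \ref{ass} holds, and $H$ is self-adjoint with domain $H^2$. The group $e^{-itH}$ is uniformly bounded on $L^2$ and on $H^2$, and therefore on $H^{1/2}$. By linearity and density, it is enough to prove \eqref{eq:ls} for $\psi_0\in H^2$.

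We apply \eqref{eq:KY} in the three variables orthogonal to $\ker\Pi_\nu$, and use unitarity in the others. This gives $\|Ue^{it\Delta/2}f\|_{L^2(\R\times\R^d)}\lesssim_H\|f\|_{L^2}$. By Duhamel's formula and Minkowski's inequality,
\[
\|U\psi\|_{L^2(0,\tau;L^2)}\lesssim_H\|\psi_0\|_{L^2}+\tau^{1/2}\|U\psi\|_{L^2(0,\tau;L^2)}.
\]
The norm on the left is finite by Hardy's inequality. Taking $\tau$ small and iterating, we obtain
\begin{equation}\label{eq:force}
\iint\rho\,|\nabla V|\lesssim_{H,T}\|\psi_0\|_{L^2}^2 .
\end{equation}

The vector field $\xi(x)=x|x|^{-1}\arctan|x|$ is smooth and bounded together with all its derivatives. Its Jacobian is symmetric and satisfies $\nabla\xi\geq\langle x\rangle^{-2}\,\mathrm{Id}$. The momentum balance reads
\begin{equation}\label{eq:mom}
\frac d{dt}\int\xi\cdot J\,dx=\int\sum_{i,l}\partial_i\xi_l\RE(\partial_i\psi^*\partial_l\psi)-\tfrac14\rho\,\Delta\diver\xi-\rho\,\xi\cdot\nabla V\,dx .
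\end{equation}
To justify it, let $\mathcal M=-i(\xi\cdot\nabla+\frac12\diver\xi)$. The left hand side equals $2\RE(-iH\psi,\mathcal M\psi)$. This quadratic form agrees with the right hand side on $C_c^\infty$, by integration by parts, and both are continuous on $H^2$.

Finally, $|\int\xi\cdot J|\leq\|\xi\psi\|_{H^{1/2}}\|\nabla\psi\|_{H^{-1/2}}\lesssim_H\|\psi_0\|_{H^{1/2}}^2$. Integrating \eqref{eq:mom} in time and using \eqref{eq:force}, we obtain \eqref{eq:ls}.
\end{proof}

Below $H^{1/2}$ there need not be any locally integrable current.

\begin{proposition}\label{pr:sharp}
Let $0\leq s<\frac12$. There is $\psi_0\in H^s(\R^d)$ such that $\partial_t|e^{it\Delta/2}\psi_0|^2$ is not the divergence of a field in $L^1_{\rm loc}((0,T)\times\R^d)$.
\end{proposition}

\begin{proof}
It suffices to consider scalar data. Fix a complex valued $\zeta\in C_c^\infty((0,T)\times\R^d)$. For $\lambda\geq1$, set $\vartheta_\lambda=\lambda x_1-\lambda^2t/2$ and
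\[
\zeta_\lambda=\lambda^{-1}e^{-i\vartheta_\lambda}\zeta,\qquad\mathcal B_\lambda(f,g)=\iint e^{it\Delta/2}f\;\overline{e^{it\Delta/2}g}\;\partial_t\zeta_\lambda .
\]
Suppose that the statement is false. The functions $\nabla\zeta_\lambda$ are uniformly bounded and supported in a fixed compact set. Hence $\sup_\lambda|\mathcal B_\lambda(f,f)|<\infty$ for every $f\in H^s$. Let $g=e^{-|x|^2}$. By polarization and the uniform boundedness principle,
\begin{equation}\label{eq:BS}
\sup_\lambda|\mathcal B_\lambda(f,g)|\leq C\|f\|_{H^s}.
\end{equation}

Write $x=(x_1,x')$ and take $f_\lambda=\exp(i\lambda x_1-\lambda^{-2}x_1^2-|x'|^2)$. Then $\|f_\lambda\|_{H^s}\lesssim\lambda^{s+1/2}$. The formula for the free evolution of a Gaussian shows that, locally uniformly as $\lambda\to\infty$,
\[
e^{-i\vartheta_\lambda}e^{it\Delta/2}f_\lambda\to\Phi:=e^{-t^2}\,e^{it\Delta_{x'}/2}e^{-|x'|^2}.
\]
Therefore $\lambda^{-1}\mathcal B_\lambda(f_\lambda,g)\to\frac i2\iint\zeta\,\Phi\,\overline{e^{it\Delta/2}g}$. Neither $\Phi$ nor $e^{it\Delta/2}g$ vanishes, so $\zeta$ can be chosen to make this limit non-zero. Since $s+\frac12<1$, this contradicts \eqref{eq:BS}.
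\end{proof}

\section{Proof of the main results}\label{sec:fin}
We begin with the two statements on admissible pairs.

\begin{proof}[Proof of Theorem \ref{th:flow}]
Let $\PP,\tilde\PP$ be regular ensembles with the same marginal $\mu$ at some time $t_0$. We disintegrate them with respect to $\gamma(t_0)$, as $\PP=\int\PP_x\,d\mu(x)$ and $\tilde\PP=\int\tilde\PP_x\,d\mu(x)$. The measure $\pi=\int\PP_x\otimes\tilde\PP_x\,d\mu(x)$ has marginals $\PP$ and $\tilde\PP$, and it is concentrated on pairs which meet at time $t_0$. By Proposition \ref{pr:sep}, it is concentrated on the diagonal. Hence
\begin{equation}\label{eq:dirac}
\PP_x=\tilde\PP_x\ \text{ is a Dirac mass for $\mu$-a.e. }x .
\end{equation}

By the superposition principle, there is a regular ensemble $\PP$ with marginals $\rho_t$. We use \eqref{eq:dirac} with $\tilde\PP=\PP$ and $t_0=0$, and we define $X$ by $\PP_x=\delta_{X(\cdot,x)}$. Then $\PP=X_\#\rho_0$, which gives (i) and (ii) of Definition \ref{def:flow}.

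Let $\tilde\PP$ be any regular ensemble, with initial marginal $\mu\leq C\rho_0$. Then $X_\#\mu\leq C\,\PP$ is also a regular ensemble, with the same initial marginal. By \eqref{eq:dirac} the two coincide, which is (iii).

Finally, \eqref{eq:dirac} with $\tilde\PP=\PP$ and $t_0=t$ shows that $\gamma(0)$ is $\PP$-a.e.\ a function of $\gamma(t)$. This is (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab}]
Let $\PP^{(j)}=X^{(j)}_\#\rho_0^{(j)}$.

\textbf{Compactness.} We have
\begin{gather*}
\int\sup_t\big|\log\langle\gamma(t)\rangle-\log\langle\gamma(0)\rangle\big|\,d\PP^{(j)}\leq\|\langle x\rangle^{-1}J^{(j)}\|_{L^1},\\
\int_{\Gamma_R}\|\dot\gamma\|_{L^2}^2\,d\PP^{(j)}\leq\mathcal I_R(\rho^{(j)},J^{(j)}).
\end{gather*}
The first bound and the tightness of $\rho_0^{(j)}$ give $\sup_j\PP^{(j)}(\Gamma\setminus\Gamma_R)\to0$ as $R\to\infty$. The second bound and the Arzel\`a--Ascoli theorem then show that $(\PP^{(j)})$ is tight. Let $\PP$ be the narrow limit of a subsequence.

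The currents $J^{(j)}$ are bounded in $L^2(0,T;L^1(B_R))$ for every $R$. Their convergence in distributions therefore implies that
\begin{equation}\label{eq:weakJ}
\int_0^t\!\!\int\zeta J^{(j)}\,dxd\tau\to\int_0^t\!\!\int\zeta J\,dxd\tau\qquad\text{for all }\zeta\in C_c([0,T]\times\R^d),
\end{equation}
uniformly in $t$. By the continuity equation, $\int\zeta\,d\rho_t^{(j)}\to\int\zeta\,d\rho_t$ uniformly in $t$ for every $\zeta\in C_c^\infty(\R^d)$. In particular, $\PP$ has marginals $\rho_t$.

\textbf{Identification of the limit.} Take $R$ so large that the construction of Section \ref{sse:loc} applies to all our pairs with the same $\chi$. Fix $n$ and $t$. On $[0,T]\times\overline{B_R}$, the functions $\varrho_n^{(j)}$ converge uniformly to $\varrho_n>0$. The fields $m_n^{(j)}$ are bounded in $L^2(0,T;W^{1,\infty})$. Hence, if $\gamma^{(j)}\to\gamma\in\Gamma_R$ uniformly,
\[
\int_0^tv_n^{(j)}(\gamma^{(j)})\,d\tau=\int_0^t\!\!\int\frac{\eta_n(\gamma(\tau)-y)\chi(y)^2}{\varrho_n(\tau,\gamma(\tau))}\,J^{(j)}(\tau,y)\,dyd\tau+o(1).
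\]
By \eqref{eq:weakJ}, this converges to $\int_0^tv_n(\gamma)\,d\tau$. Since $\Gamma_R$ is open, Skorokhod's representation theorem, Fatou's lemma and \eqref{eq:mean} give
\[
\int_{\Gamma_R}|D_n\gamma(t)|\,d\PP\leq\liminf_j\int_{\Gamma_R}|D_n^{(j)}\gamma(t)|\,d\PP^{(j)}\leq C_R2^{-n}.
\]
Now let $n\to\infty$. Since $v_n\to v$ in $L^1(\varrho\,dxdt)$ and $\PP$ has marginals $\rho_t$, we obtain $\gamma(t)=\gamma(0)+\int_0^tv(\gamma)\,d\tau$ for $\PP$-a.e.\ $\gamma\in\Gamma_R$. We apply this to all rational $t$ and all large integers $R$. It follows that $\PP$ is a regular ensemble. By Theorem \ref{th:flow}, $\PP=X_\#\rho_0$, and so the whole sequence converges.

\textbf{Convergence in measure.} Given $\delta>0$, choose a continuous map $Y:\R^d\to\Gamma$ with $\int\min(1,\|X-Y\|_\Gamma)\,d\rho_0<\delta$. The function $\gamma\mapsto\min(1,\|\gamma-Y(\gamma(0))\|_\Gamma)$ is bounded and continuous. Therefore
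\[
\limsup_j\int\min(1,\|X^{(j)}-Y\|_\Gamma)\,d\rho_0^{(j)}\leq\delta .
\]
The convergence in total variation allows us to replace $\rho_0^{(j)}$ by $\rho_0$. Since $\delta$ is arbitrary, the triangle inequality gives \eqref{eq:conv}.
\end{proof}

We can now return to the Schr\"odinger equation.

\begin{proof}[Proof of Theorem \ref{th:main}]
The pair \eqref{eq:mad} is admissible by Lemma \ref{le:polar}, so Theorem \ref{th:flow} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:coulomb}]
Part (i) follows from Proposition \ref{pr:ls} and Theorem \ref{th:main}. Part (iii) is Proposition \ref{pr:sharp}.

In the setting of (ii), we have $\psi^{(j)}\to\psi$ in $C([0,T];L^2)$. By \eqref{eq:ls}, $\nabla\psi^{(j)}\rightharpoonup\nabla\psi$ weakly in $L^2(0,T;L^2_{\rm loc})$. Hence $\rho_0^{(j)}\to\rho_0$ in $L^1$, and $J^{(j)}\to J$ in distributions. The quantities $\mathcal I_R(\rho^{(j)},J^{(j)})$ are bounded by \eqref{eq:IR} and \eqref{eq:ls}. Theorem \ref{th:stab} gives \eqref{eq:conv}.
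\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{th:flow}, we only have to check admissibility.

(i) By definition, these solutions satisfy \eqref{eq:divcurl} in $\R^3$. The bounds on mass and energy give $\sqrt\rho\in L^\infty(0,T;H^1)$ and $\Lambda,B\in L^\infty(0,T;L^2)$. Thus $J$ is integrable, and $\rho$ has a narrowly continuous representative. Since $H^1(\R^3)\subset L^4$, the product $\rho B$ is integrable as well.

(ii) By \cite[Theorem 8.3.1]{AGS}, the pair $(\rho,\rho v)$ solves the continuity equation and $\iint\rho|v|^2<\infty$. Moreover, for a.e.\ $t$, the field $v(t)$ is the limit in $L^2(\rho_t)$ of gradients $\nabla\zeta_j$ of test functions. We pass to the limit in
\[
\nabla\wedge(\rho\nabla\zeta_j)=2\nabla\sqrt\rho\wedge(\sqrt\rho\,\nabla\zeta_j),
\]
and we obtain \eqref{eq:divcurl} with $\Lambda=\sqrt\rho\,v$ and $B=0$.
\end{proof}

\end{document}
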